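# Optimal Auctions for Correlated and Anonymous Bidders: A Sharp Threshold at e/(e+1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well the optimal randomized dominant-strategy auction can be approximated, given oracle access to a correlated prior. Let there be $n$ bidders with at most $m$ values each, and put $N=nm$. Lookahead auctions are known to achieve every ratio below $e/(e+1)\approx0.731$ in polynomial time. We prove unconditionally that every larger ratio requires $N^{\Omega(\log N/\log\log N)}$ queries. This answers a question of Dobzinski, Fu and Kleinberg. We also give an exactly truthful $(1-\varepsilon)$-optimal auction that runs in time $N^{O_\varepsilon(\log N\log\log N)}$, so the exponent is tight up to $\log\log$ factors. As a consequence, we obtain an approximation scheme for the optimal anonymous auction of Tzamos and Wilkens, for arbitrary independent priors with finite support and any number of units.

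## 1. Introduction

Tzamos and Wilkens [TW] showed that the best anonymous auction for independent bidders is the optimal auction for a correlated prior, obtained by shuffling the bidders. They described this auction for digital goods and for regular posteriors, and asked how hard it is to compute.

The shuffled prior has exponentially large support. Their question is therefore a case of a basic problem going back to Ronen [R]: how much of the optimal revenue can be obtained efficiently from many correlated bidders, when the prior can only be queried? We settle this problem for randomized auctions.

### Model

Bidder $i$ has a value in a known finite set $V_i\subset\mathbb Q_{\ge0}$ with $|V_i|\le m$. We assume $n,m\ge2$. The profile $v$ is drawn from an arbitrary prior $\mu$ on $\prod_iV_i$.

An auction for $B$ identical units has allocation probabilities $x_i(v)\in[0,1]$ with $\sum_ix_i(v)\le B$, and expected payments $p_i(v)$. The case $B=1$ is a single item, and $B=n$ is digital goods. The auction is **truthful** if, for all $i,v,v_i'$,
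$$v_ix_i(v)-p_i(v)\ge\max\{0,\;v_ix_i(v_i',v_{-i})-p_i(v_i',v_{-i})\}.$$
This is dominant-strategy truthfulness in expectation together with ex-post individual rationality, as in [TW, DFK]. Let $\mathrm{OPT}(\mu)$ be the largest expected revenue of a truthful auction.

An **auction algorithm** receives the sets $V_i$, the bids and an oracle for $\mu$. It outputs winners and payments, and it must induce a truthful auction for every $\mu$. It has **ratio** $\alpha$ if its expected revenue is always at least $\alpha\,\mathrm{OPT}(\mu)$.

Our algorithm uses only the **point oracle**, which returns $\mu(v)$. Our lower bound holds for the stronger **threshold oracle**. This returns $\mu(I_1\times\dots\times I_n)$ exactly, where each $I_i$ is a single value, an initial segment of $V_i$, or a final segment of $V_i$. It provides all marginals, the joint distribution function, conditional distributions given the values of any set of bidders, and samples. In particular it subsumes the oracle of [DFK].

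### Previous results

For a single item, the following was known.

- Ronen's lookahead auction has ratio $1/2$ [R].
- Dobzinski, Fu and Kleinberg [DFK] showed that the $k$-lookahead auction runs in polynomial time for fixed $k$ and has ratio $(2k-1)/(3k-1)$. They asked for the best ratio achievable in polynomial time.
- Chen, Hu, Lu and Wang [CHLW] improved the guarantee to $e^{1-1/k}/(e^{1-1/k}+1)$, which tends to $e/(e+1)$. To our knowledge this is the best previous ratio.
- Dobzinski and Uziely [DU] showed that $e/(e+1)$ is tight for lookahead auctions.
- Ronen and Saberi [RS] showed that deterministic polynomial-time ascending auctions cannot beat $3/4$.

The last two results concern restricted classes of auctions. The NP-hardness result of [PP] concerns the deterministic optimum. None of these excludes a polynomial-time approximation scheme for randomized auctions.

### New results

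**Theorem 1.** Fix $\alpha>e/(e+1)$. For infinitely many $N$, every single-item auction algorithm with ratio $\alpha$ makes $N^{\Omega(\log N/\log\log N)}$ expected threshold-oracle queries on some input with $nm=N$.

With [DFK, CHLW], this shows that **the supremum of the ratios achievable in polynomial time is exactly $e/(e+1)$.**

**Theorem 2.** For every fixed $\varepsilon>0$ and every supply $B$, there is an auction algorithm with ratio $1-\varepsilon$ that uses the point oracle and runs in time $N^{O_\varepsilon(\log N\log\log N)}$.

Thus every fixed ratio strictly between $e/(e+1)$ and $1$ has query complexity $N^{(\log N)^{1\pm o(1)}}$. Running times omit a factor polynomial in the bit length of the data, and we allow coin flips with rational bias.

An auction is **anonymous** if permuting the bids permutes the allocations and payments.

**Theorem 3.** Let independent priors be given explicitly on a common set of $m$ values.

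1. For every $B$, an anonymous truthful auction earning a $1-\varepsilon$ fraction of the optimal anonymous revenue can be run in time $N^{O_\varepsilon(\log N\log\log N)}$.
2. For digital goods, time $\mathrm{poly}(N,1/\varepsilon)$ suffices.
3. Computing the allocation of an exactly optimal anonymous auction is #P-hard, even for digital goods.

The construction behind Theorem 1 also rules out polynomial local computation algorithms for set cover (Corollary 6).

## 2. Preliminaries

We use the discrete form of Myerson's lemma [M]. Let $z^-$ be the predecessor of $z$ in $V_i$, and define
$$p_i^x(v)=\sum_{z\in V_i,\ z\le v_i}z\,\bigl(x_i(z,v_{-i})-x_i(z^-,v_{-i})\bigr).\tag{1}$$
The subtracted term is $0$ when $z=\min V_i$.

In a truthful auction, $x_i$ is nondecreasing in $v_i$ and $p_i\le p_i^x$. The latter follows by adding individual rationality of the lowest value to the constraints that each $z$ does not prefer to report $z^-$. Conversely, every monotone $x$ is truthful with payments $p^x$, since each bidder then faces a lottery over posted prices.

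## 3. Hidden line packings

Let $\Omega$ be a finite set. A **line** in $\Omega^n$ is a pair $(i,u_{-i})$, identified with the $|\Omega|$ points that agree with $u_{-i}$. Write $\ell_i(u)$ for the line through $u$ in direction $i$.

A **pattern** $\sigma$ gives every line a status, either $1$ (allowed) or $0$ (forbidden). A **packing** gives every line a weight $y(\ell)\ge0$ such that $\sum_iy(\ell_i(u))\le1$ for all $u$. With $u$ uniform on $\Omega^n$, define
$$\mathrm{val}(\sigma)=\max_{\text{packings }y}\ \mathbb E_u\sum_i\sigma(\ell_i(u))\,y(\ell_i(u))\in[0,1].$$
The expectation equals $|\Omega|^{1-n}\sum_\ell\sigma(\ell)y(\ell)$. Hence any set $H$ of points that meets every allowed line satisfies
$$\mathrm{val}(\sigma)\le |H|\,|\Omega|^{1-n}.\tag{2}$$

**Theorem 4.** Fix $\kappa\ge1$, let $n$ be sufficiently large, and set
$$\delta=(\ln n)^{-\kappa},\qquad D=\Bigl\lfloor\frac{\ln n}{2(\kappa+2)\ln\ln n}\Bigr\rfloor,\qquad M=36n^4,\qquad\Omega=[D]\times[M].$$
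There are distributions $\mathcal P_0,\mathcal P_1$ on patterns with the following properties.

- **(a)** Under $\mathcal P_0$, there is a set of points of expected size at most $\delta|\Omega|^{n-1}$ that meets every allowed line. Thus $\mathbb E\,\mathrm{val}\le\delta$.
- **(b)** Under $\mathcal P_1$, $\mathbb E\,\mathrm{val}\ge1-2\delta$.
- **(c)** Suppose an algorithm queries at most $q$ statuses in expectation on every pattern. Then its output distributions under $\mathcal P_0$ and $\mathcal P_1$ have total variation distance at most $qn^{-D}$.

The idea is that there are two ways to allow a small fraction of the lines. Lines chosen independently pack well. Lines chosen because they pass through a few special points pack badly. Distinguishing the two requires finding a special point. We iterate this, letting a line's status at one level decide which way is used at the next level. The search costs then multiply.

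### Construction

Write a symbol of $\Omega$ as $(t,c)$, with **tier** $t$ and **label** $c$. For $0\le j\le D$, the **$j$-truncation** of a string of symbols erases the labels of all symbols of tier greater than $j$.

A **level-$j$ point** is the $j$-truncation of a point. A **level-$j$ line** is a pair $\lambda=(i,w_{-i})$, where $w_{-i}$ is the $j$-truncation of some $u_{-i}$. Level-$D$ lines are ordinary lines. For a level-$j$ line with $j\ge1$, we make three definitions.

- Its **points** are the $M$ level-$j$ points $\lambda[c]$ obtained by inserting $(j,c)$ into position $i$.
- Its **parent** is the level-$(j-1)$ line obtained by truncating $w_{-i}$.
- Its **cube** is the $(j-1)$-truncation of $\lambda[c]$, which does not depend on $c$.

Two distinct level-$j$ lines share at most one point, and if they share one, they have the same cube. The parent of a line is determined by its cube and its direction. So *the lines of one cube have at most $n$ parents in total.*

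Let $\rho=\delta/(D^2M)$. At each level $j\ge1$, give every point a **shared coin**, and give every line $M$ **private coins**. All coins are independent and equal $1$ with probability $\rho$.

For $b\in\{0,1\}$, let $\sigma_0\equiv b$. For a level-$j$ line $\lambda$, let
$$\sigma_j(\lambda)=\begin{cases}\text{the OR of its private coins}&\text{if }\sigma_{j-1}(\text{parent of }\lambda)=1,\\ \text{the OR of the shared coins at its points}&\text{otherwise.}\end{cases}$$
Let $\mathcal P_b$ be the law of $\sigma_D$.

### Proof of (a)

Let $H$ be the set of $u\in\Omega^n$ such that, for some $j\ge1$, the $j$-truncation of $u$ has shared coin $1$. Then
$$\mathbb E|H|\le D\rho|\Omega|^n=\delta|\Omega|^{n-1}.$$

Take $b=0$ and an allowed line $(i,u_{-i})$. Let $j\ge1$ be the first level at which its truncation $\lambda$ has status $1$. The parent of $\lambda$ has status $0$, so some $\lambda[c]$ has shared coin $1$. Inserting $(j,c)$ into position $i$ of $u_{-i}$ gives a point of $H$ on the line. The bound on val follows from (2). ∎

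### Proof of (b)

Call a line **good** if, at every level $j\ge1$, its truncation has a private coin equal to $1$. When $b=1$, good lines are allowed. A line is good with probability $p^D$, where
$$p=1-(1-\rho)^M\ge\frac{\delta}{2D^2}\ge(\ln n)^{-(\kappa+2)}.$$
Hence $d:=np^D\ge\sqrt n$. Lines in different directions use disjoint sets of private coins.

Give weight $1/((1+\delta)d+1)$ to each good line all of whose points lie on at most $(1+\delta)d$ other good lines. Give all other lines weight $0$. This is a packing.

Conditional on a line being good, the Chernoff bound and a union bound show that it gets weight $0$ with probability at most $|\Omega|\exp(-\delta^2d/3)$. For large $n$,
$$\mathbb E\,\mathrm{val}\ge\frac{d\,\bigl(1-|\Omega|\exp(-\delta^2d/3)\bigr)}{(1+\delta)d+1}\ge1-2\delta.\qquad∎$$

### Proof of (c)

**Lemma 5.** Let $A$ make at most $q$ expected queries on every assignment of statuses to level-$j$ lines. There is an algorithm $A'$ with the following property. For every fixed $\sigma_{j-1}$, it makes at most $q/n$ expected queries to $\sigma_{j-1}$, and its output has the same law as that of $A$ run on the random $\sigma_j$ generated from $\sigma_{j-1}$.

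*Proof.* We may assume that $A$ never repeats a query. Its answers can be generated lazily as follows. For each queried line, draw $M$ fresh coins, one per point. If its parent has status $0$, then at each point that lies on an earlier queried line with parent status $0$, overwrite the fresh coin by that earlier line's coin. Return the OR of the resulting coins. This gives the correct distribution.

The algorithm $A'$ runs this procedure but postpones reading parents. Every cube starts **closed**. After drawing the fresh coins for a line in a closed cube, $A'$ **opens** the cube in either of two cases:

1. $\sqrt M$ lines of this cube have already been queried.
2. The new line shares a point with an earlier queried line, and one of their two coins at that point is $1$.

On opening a cube, $A'$ reads its at most $n$ parents. It follows the lazy procedure literally in that cube from then on, starting with the current query. While a cube is closed, any overwriting would replace $0$ by $0$, so $A'$ can return the OR of the fresh coins without knowing the parents. The simulation is therefore exact.

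Case 1 causes at most $q/\sqrt M$ openings in expectation.

For case 2, condition on the randomness of $A$, all previous queries and answers, and all previous opening times. Suppose the next line belongs to a closed cube with $r<\sqrt M$ earlier lines. The conditioning restricts the coins of that cube in only two ways. Coins at points common to two earlier lines are $0$, and the OR of each earlier line's remaining coins equals its answer.

These conditions factor over the earlier lines, and each such line has at least $M-r\ge M/2$ remaining coins. So any specified earlier coin equals $1$ with conditional probability at most
$$\frac{\rho}{1-(1-\rho)^{M/2}}\le\frac4M,$$
where we used $\rho M\le1$. A fresh coin equals $1$ with probability at most $1/M$. The new line meets each earlier line at most once, so case 2 has probability at most $5r/M\le5/\sqrt M$.

In total, $A'$ makes at most $6nq/\sqrt M=q/n$ expected queries. ∎

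Apply the lemma $D$ times. The resulting algorithm queries $\sigma_0$ with probability at most $qn^{-D}$, and until it does, its behavior does not depend on $b$. This proves (c), and with it Theorem 4. ∎

### A consequence for local computation

A local computation algorithm for set cover answers whether a given set belongs to one consistent cover. A probe names a set or an element and returns its incidences. Let $\Delta$ bound set sizes and element frequencies. Known algorithms with logarithmic approximation ratio use a number of probes quasi-polynomial in $\Delta$ [GMRV, MRRS]. This cannot be made polynomial.

**Corollary 6.** A local computation algorithm for set cover with expected approximation ratio $(\log\Delta)^{O(1)}$ needs $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ probes.

*Proof.* Take the allowed lines as elements and the points as sets, so that $\Delta=|\Omega|\le n^5$. A probe costs at most $n$ status queries. Ask whether a uniformly random point is in the cover.

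For $\kappa$ large enough, (a) shows that the answer is yes with probability $o(1/|\Omega|)$ under $\mathcal P_0$. By (b) and (2), it is yes with probability at least $(1-2\delta)/|\Omega|$ under $\mathcal P_1$. By (c), $n^{D-O(1)}$ probes are needed. ∎

## 4. Proof of Theorem 1

We turn a pattern $\sigma$ into a prior $\mu_\sigma$ on one strong bidder, numbered $0$, and $n$ weak bidders.

The weak bids jointly encode the highest value that the strong bidder can have. The seller would like to charge her that value, and to sell to a weak bidder if she refuses. This will be profitable only through weak bidders whose own bids do not affect the encoded value. Those bidders correspond to allowed lines, and choosing among them truthfully amounts to packing lines.

Since $\alpha(1+1/e)>1$, we can fix a small rational $\gamma>0$ with
$$\alpha\bigl(1+(1/e-\gamma)(1-2\gamma)\bigr)\ge1+4\gamma.\tag{3}$$

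### The strong bidder

The following equal-revenue family, and the idea of selecting its member by a modular sum of bids, are adapted from [DU].

Let $L$ be a large constant power of two. Put $J=\lfloor(1-1/e)L\rfloor$ and $\beta=J/L$. The strong bidder's possible values are
$$h_j=\frac{1-j/L}{1-j/J}\qquad(0\le j<J),$$
so $1=h_0<\dots<h_{J-1}\le L$. For a **secret** $s\in\mathbb Z_L=\{0,\dots,L-1\}$, put $\bar s=\min(s,J-1)$. Given $s$, her value $z$ satisfies
$$\Pr[z\ge h_j\mid s]=\mathbf 1[j\le s]/h_j.$$
We need three facts.

- **(G1)** Given $s$, each price $h_j$ with $j\le\bar s$ earns exactly $1$. Higher prices earn $0$.
- **(G2)** If $s$ is uniform, then $z$ is uniform on its $J$ values. Indeed, $\Pr[z\ge h_j]=(1-j/L)/h_j=1-j/J$.
- **(G3)** If $s$ is uniform and $L$ is large enough, then $\beta\Pr[z<h_{\bar s}]\ge1/e-\gamma$.

For (G3), note that $1/h_{J-1}=O(1/L)$. With $\beta_*=1-1/e$, the left side therefore tends to
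$$\beta_*\Bigl(1-\int_0^{\beta_*}\frac{1-\theta/\beta_*}{1-\theta}\,d\theta\Bigr)=(1-\beta_*)\ln\frac1{1-\beta_*}=\frac1e$$
as $L\to\infty$. Fix such an $L$.

### The weak bidders

Use Theorem 4 with $\kappa=1$, and take $n\ge L$ large enough that $L\delta\le\gamma$. Identify $\Omega$ with a cyclic group. Choose:

- a field $\mathbb F$ of characteristic two with $n\le|\mathbb F|<2n$;
- distinct elements $\xi_1,\dots,\xi_n\in\mathbb F$;
- a map $\pi:\mathbb F\to\mathbb Z_L$ whose fibers all have the same size.

Let $R=\lceil n/\gamma\rceil$. Weak bidder $i$ has a type
$$\tau_i=(g_i,u_i,a_i,f_i)\in[R]\times\Omega\times\mathbb Z_L\times\mathbb F.$$
Order types lexicographically, and identify them in this order with equally spaced values in $[\beta,\beta+\gamma]$. The instance then has size $n\le N\le n^8$ for large $n$.

Under $\mu_\sigma$, the weak profile $\tau$ is uniform on
$$S=\Bigl\{\tau:\ \sum_iu_i=0,\ \ \sum_if_i=0\Bigr\}.$$
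The strong bidder's value is then drawn using the secret
$$s(\tau)=\pi\Bigl(\sum_i\xi_if_i\Bigr)+\sum_{i:\ \sigma(\ell_i(u))=0}a_i\pmod L.$$

The field coordinates provide the following property.

**(U)** Fix all coordinates of a profile in $S$ except $f_i$ and $f_k$, where $i\ne k$. As $(f_i,f_k)$ ranges over the pairs with the required sum, $s(\tau)$ is uniform, whatever $\sigma$ is.

This holds because $\xi_i\ne\xi_k$, so $\xi_if_i+\xi_kf_k$ takes each value in $\mathbb F$ exactly once.

### Revenue and oracle simulation

**Lemma 7.** $\;1+(1/e-\gamma)\,\mathrm{val}(\sigma)\le\mathrm{OPT}(\mu_\sigma)\le1+2\gamma+L\,\mathrm{val}(\sigma)$.

*Proof of the lower bound.* Let $y$ be an optimal packing supported on allowed lines. If $\tau\in S$, offer the strong bidder the price $h_{\bar s(\tau)}$. Otherwise make her no offer.

Now consider a weak bidder $i$ whose line $\ell_i(u)$ is allowed. The bids $\tau_{-i}$ determine the unique $u_i,f_i$ that complete them to a profile in $S$. All such completions have the same secret $s_i$, because $a_i$ does not enter the formula. Sell to $i$ at price $\beta$ with probability
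$$y(\ell_i(u))\cdot\mathbf 1[z<h_{\bar s_i}].$$
Weak bidders on forbidden lines get nothing. No weak bidder's outcome depends on her own bid, and her value is at least $\beta$. So the auction is truthful.

If $\tau\notin S$, feasibility follows because $y$ is a packing. If $\tau\in S$, every $s_i$ equals $s(\tau)$. Weak bidders are then served only when the strong bidder refuses, and the packing constraint again gives feasibility.

The strong bidder pays $1$ in expectation by (G1). By (U), the secret is uniform conditional on $u$. Under the prior, each $\ell_i(u)$ is a uniformly random line in direction $i$. So the weak bidders pay $\beta\Pr[z<h_{\bar s}]\,\mathrm{val}(\sigma)$, and (G3) applies.

*Proof of the upper bound.* Let $x$ be the allocation of any truthful auction. By (1) and (G1), the strong bidder's expected payment given $\tau$ is at most
$$x_0(\tau,h_{\bar s(\tau)}).\tag{4}$$

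For $i\ge1$, let $y_i(\tau,z)$ be the allocation that $i$ would get by bidding the lowest type with first coordinate $g_i$. Then $y_i\le x_i$, and $y_i$ does not depend on $u_i,a_i,f_i$.

By monotonicity, $x_i-y_i$ is at most the increase in $y_i$ when $g_i$ is raised by one, where we set $y_i=1$ at $g_i=R+1$. The coordinate $g_i$ is uniform and independent of the other bids, so these increases telescope to give $\mathbb E[x_i-y_i]\le1/R$. Weak values are at most $\beta+\gamma$, so the weak bidders pay at most
$$\gamma+\beta\,\mathbb E\sum_{i\ge1}x_i\ \le\ 2\gamma+\beta\,\mathbb E\sum_{i\ge1}y_i.$$
We split the last sum according to the status of $\ell_i(u)$.

*Forbidden lines.* Fix all coordinates of $\tau$ except $a_i$, and suppose $\ell_i(u)$ is forbidden. As $a_i$ varies, the secret is uniform, while the function $z\mapsto y_i(\tau,z)$ stays the same. By (G2),
$$\beta\,\mathbb E[y_i(\tau,z)]=\frac1L\sum_{j<J}y_i(\tau,h_j)\le\mathbb E\bigl[y_i(\tau,h_{\bar s(\tau)})\bigr].$$
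Hence the forbidden lines and the term (4) together contribute at most
$$\mathbb E\sum_{i\ge0}x_i(\tau,h_{\bar s(\tau)})\le1.$$

*Allowed lines.* Use $y_i(\tau,z)\le\sum_{j<J}y_i(\tau,h_j)$. Fix $j$ and the vectors $g,a,f$. Then $y_i(\tau,h_j)$ depends only on $\ell_i(u)$. These weights form a packing, because $\sum_iy_i\le\sum_ix_i\le1$ at every $u\in\Omega^n$. Each $\ell_i(u)$ is uniform given $g,a,f$, so this $j$ contributes at most $\mathrm{val}(\sigma)$. There are $J\le L$ values of $j$. ∎

**Lemma 8.** A threshold-oracle query to $\mu_\sigma$ can be answered exactly with $n(n+1)$ status queries. A sample from $\mu_\sigma$ needs $n$ status queries.

*Proof.* The claim about samples follows from the definition of $\mu_\sigma$.

Call the $|\mathbb F|$ consecutive types that share $(g_i,u_i,a_i)$ a **cell**. For a weak bidder, the queried set splits disjointly as $I_i=I_i'\cup I_i''$, where $I_i'$ is a union of cells and $I_i''$ lies inside one cell. Expand the query into the resulting $2^n$ products.

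If a product has two factors $I_i'$ and $I_k'$, then $f_i$ and $f_k$ are unrestricted in it. By (U), its probability does not depend on $\sigma$.

Each of the other $n+1$ products fixes all but at most one of $u_1,\dots,u_n$. The equation $\sum_iu_i=0$ leaves at most one possible $u$. The statuses of the $n$ lines through that $u$ determine the product's probability. ∎

### Completing the proof

Suppose an auction algorithm has ratio $\alpha$ and makes at most $Q$ expected queries on every input of this size.

Given access to $\sigma$, draw $v\sim\mu_\sigma$. Using Lemma 8, run the algorithm on each of the at most $N$ profiles that differ from $v$ in at most one bid. Let $Z$ be the expression $\sum_ip_i^x(v)$ from (1), with each allocation probability replaced by the observed indicator of winning. Then $|Z|\le NL$.

The conditional mean of $Z$ is the revenue of the truthful auction $(x,p^x)$, which earns at least as much as the algorithm. So
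$$\alpha\,\mathrm{OPT}(\mu_\sigma)\le\mathbb E[Z\mid\sigma]\le\mathrm{OPT}(\mu_\sigma).$$
By Theorem 4, Lemma 7 and (3), we have $\mathbb EZ\le1+3\gamma$ under $\mathcal P_0$, and $\mathbb EZ\ge1+4\gamma$ under $\mathcal P_1$. The two laws of $Z$ thus have total variation distance at least $\gamma/(2NL)$. Theorem 4(c) gives
$$\bigl(n+NQ\,n(n+1)\bigr)\,n^{-D}\ge\frac{\gamma}{2NL}.$$
Hence $Q\ge n^{D-O(1)}=N^{\Omega(\log N/\log\log N)}$. ∎

**Remark.** The theorem also holds for priors with full support. Mix $\mu_\sigma$ with the uniform distribution, using weight $\gamma/(4L)$. The oracle can still be simulated, and OPT changes by at most $\gamma/4$, so a constant gap remains.

## 5. Proof of Theorem 2

We write the optimal auction as an exponentially large packing program. We then evaluate a near-optimal solution only at the coordinates needed for the submitted bids.

The ascent method below follows the approach of [AK, AO]. Local solution of packing programs is due to [KMW], and query-by-query simulation of local algorithms to [PR]. The use of sampling to shrink the recursion is in the spirit of [GMRV, KMNT]. We give a self-contained analysis.

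### The program

A **ray** $r=(i,v_{-i},z)$, with $z\in V_i$, is the set of profiles $(v_i,v_{-i})$ with $v_i\ge z$. Its weight is $w_r=z\,\mu(r)$. Let $y_r\ge0$ represent the jump of $x_i(\cdot,v_{-i})$ at $z$. By Section 2, OPT is the maximum of $w\cdot y$ subject to
$$\sum_{r\ni v}y_r\le B\quad\text{for all }v,\qquad\qquad\sum_zy_{(i,v_{-i},z)}\le1\quad\text{for all }i,v_{-i}.$$
Delete rays of weight zero and any constraints that become empty. For a constraint $a$, write $r\in a$ if $y_r$ occurs in it, and write $b_a\in[1,n]$ for its right side.

A constraint contains at most $N$ rays, and a ray occurs in at most $m+1\le N$ constraints. For fixed $i$ and $z$, the ray weights sum to the revenue of offering price $z$ to bidder $i$ alone. Setting $W_a=2\max_{r\in a}w_r$, we get
$$\sum_rw_r\le N\cdot\mathrm{OPT},\qquad\sum_ab_aW_a\le4N^2\cdot\mathrm{OPT}.\tag{5}$$

### An ascent method that tolerates errors

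Assume $\varepsilon\le1/20$ is rational, and set
$$K=\Bigl\lceil\frac{\ln(4N^2/\varepsilon)}{\varepsilon}\Bigr\rceil,\qquad\eta=\frac{\varepsilon^2}K,\qquad T=\Bigl\lceil\frac{\ln(2N)}{\varepsilon^2\eta}\Bigr\rceil=O_\varepsilon(\log^2N).$$
For a vector $y$, define loads, prices and costs by
$$\Lambda_a=\frac1{b_a}\sum_{r\in a}y_r,\qquad P_a=W_a\Lambda_a^K,\qquad c_r=\sum_{a\ni r}P_a.$$
Start from $y_r^0=1/(2N)$. Given estimates $\hat c_r^t$ of the costs at $y^t$, update by
$$y_r^{t+1}=\begin{cases}(1+\eta)\,y_r^t&\text{if }\hat c_r^t\le w_r\quad\text{(up)},\\(1-\varepsilon\eta)\,y_r^t&\text{otherwise}\quad\text{(down)}.\end{cases}\tag{6}$$
A bar denotes an average over $t=0,\dots,T-1$.

**Lemma 9.** Suppose every estimate is within a factor $\exp(\pm\varepsilon^2)$ of the true cost. Then $\bar y$ is feasible and $w\cdot\bar y\ge(1-17\varepsilon)\,\mathrm{OPT}$.

*Proof.* **Feasibility.** The vector $y^0$ is feasible. A load of at most $1/(1+\eta)$ is at most $1$ after one step. If the load of $a$ is larger, then $P_a\ge\exp(-\varepsilon^2)W_a$. Every $r\in a$ then has $\hat c_r\ge2\exp(-2\varepsilon^2)w_r>w_r$ and moves down. So every $y^t$ is feasible.

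**Average cost is large.** Suppose $r$ moves up $U$ times. Since $y_r^T\le1$,
$$U\eta/2-2\varepsilon\eta T\le\ln(2N)\le\varepsilon^2\eta T,$$
so $U\le5\varepsilon T$. In every other round, $c_r\ge\exp(-\varepsilon^2)w_r$. Hence $\bar c_r\ge(1-6\varepsilon)w_r$. Multiplying by an optimal solution and summing over $r$ gives
$$\sum_ab_a\bar P_a\ge(1-6\varepsilon)\,\mathrm{OPT}.$$

By considering whether $\Lambda_a\ge1-\varepsilon$, we see that $\Lambda_aP_a\ge(1-\varepsilon)P_a-(1-\varepsilon)^KW_a$. By (5), $(1-\varepsilon)^K\sum_ab_aW_a\le\varepsilon\,\mathrm{OPT}$. Since $c\cdot y=\sum_ab_a\Lambda_aP_a$, it follows that
$$\overline{c\cdot y}\ge(1-8\varepsilon)\,\mathrm{OPT}.\tag{7}$$

**Average revenue is nearly as large.** Let
$$\Phi(y)=w\cdot y-\sum_a\frac{b_aW_a\Lambda_a^{K+1}}{K+1},\qquad\text{so that}\qquad\frac{\partial\Phi}{\partial y_r}=w_r-c_r.$$
The initial loads are at most $1/2$, so $\Phi(y^0)\ge-\varepsilon\,\mathrm{OPT}$. Feasibility gives $\Phi(y^T)\le\mathrm{OPT}$.

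Let $\tilde c_r$ be the average of $c_r$ along the segment from $y^t$ to $y^{t+1}$. It is within a factor $\exp(\pm\varepsilon^2)$ of $c_r^t$. A down move contributes $\varepsilon\eta\,y_r^t(\tilde c_r-w_r)$ to the change in $\Phi$. An up move has $\tilde c_r\le(1+3\varepsilon^2)w_r$, so it contributes
$$\eta\,y_r^t(w_r-\tilde c_r)\ge\varepsilon\eta\,y_r^t(\tilde c_r-w_r)-6\varepsilon^2\eta\,y_r^tw_r.$$
Therefore
$$\Phi(y^{t+1})-\Phi(y^t)\ge\varepsilon\eta\bigl[(1-\varepsilon^2)\,c^t\cdot y^t-(1+6\varepsilon)\,w\cdot y^t\bigr].$$
Sum over $t$, and use (7) and $\varepsilon\eta T\ge1/\varepsilon$. This gives $(1+6\varepsilon)\,w\cdot\bar y\ge(1-11\varepsilon)\,\mathrm{OPT}$, which implies the claim. ∎

### Estimating costs by sampling

Consider the incidence graph whose nodes are the rays and the constraints. Its degrees are at most $N$. Each node $g$ keeps a positive number $\theta_g^t$ and an estimate $S_g^t$ of the neighbor sum $\sum_{g'\sim g}\theta_{g'}^t$. We set
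$$\theta_r^t=y_r^t,\qquad\theta_a^t=W_a(S_a^t/b_a)^K,\qquad\hat c_r^t=S_r^t.$$
At time $0$ all sums are computed exactly. Each later round has three stages:

1. Update the rays by (6).
2. Update every $S_a$, and hence every $\theta_a$.
3. Update every $S_r$.

To update $S_g$, draw $s$ independent neighbors $g'$ by the procedure $\mathrm{Sample}(g,t)$ below. Multiply $S_g^t$ by the empirical mean of the ratios $\theta_{g'}^{t+1}/\theta_{g'}^t$. These ratios always lie in $[1/2,2]$. For rays they lie in $[1-\varepsilon\eta,1+\eta]$, and for constraints they are $K$-th powers of numbers in that interval.

$\mathrm{Sample}(g,0)$ returns a neighbor with probability proportional to $\theta^0$. For $t\ge1$, $\mathrm{Sample}(g,t)$ makes up to $s$ attempts. Each attempt draws $g'$ from $\mathrm{Sample}(g,t-1)$ and accepts it with probability $\theta_{g'}^t/(2\theta_{g'}^{t-1})\in[1/4,1]$. If all attempts fail, the last draw is returned.

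Each pair $(g,t)$ has its own section of a random tape, which supplies all the sampling coins for its empirical mean. Every quantity is therefore a function of the tape and the prior. *None depends on the submitted bids.*

**Accuracy.** Condition on all earlier stages. Without the limit on attempts, $\mathrm{Sample}(g,t)$ would be exactly proportional to $\theta^t$. The expected empirical mean would then be the true ratio
$$\sum_{g'\sim g}\theta_{g'}^{t+1}\Big/\sum_{g'\sim g}\theta_{g'}^t.$$
With the limit, the total variation error $d_t$ satisfies $d_0=0$ and $d_t\le s\,d_{t-1}+(3/4)^s$. So $d_t\le s^T(3/4)^s$.

Let $\zeta=\varepsilon^2/((K+1)T)$. Call a mean **accurate** if it is within a factor $\exp(\pm\zeta)$ of the true ratio. By Hoeffding's inequality, a mean is inaccurate with probability at most
$$\varphi=s^{T+1}(3/4)^s+2\exp(-s\zeta^2/18).$$
Take $s=\lceil C(T/\zeta)^2\rceil$ for a large absolute constant $C$. Then $s=\mathrm{poly}(\log N,1/\varepsilon)$ and
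$$\varphi\,T\,N^{2T+3}\le\varepsilon/N.\tag{8}$$

### The auction

Set $y_r^*=\bar y_r$ if $\bar y$ satisfies every constraint containing $r$, and set $y_r^*=0$ otherwise. For every tape, $y^*$ is feasible.

On bids $v$, evaluate $y_r^*$ for the at most $N$ rays containing $v$, and put
$$x_i=\sum_{z\le v_i}y^*_{(i,v_{-i},z)},\qquad p_i=\sum_{z\le v_i}z\,y^*_{(i,v_{-i},z)}.$$
To choose the winners, place half-open intervals of lengths $x_i$ end to end, and select those that meet a uniformly random translate of $\mathbb Z$. This selects at most $B$ bidders, with marginals $x_i$. Winner $i$ pays $p_i/x_i\le v_i$. The auction is truthful for every tape, and hence truthful overall.

**Revenue.** For the analysis, run a second, *corrected* process on the same tape. It replaces each inaccurate mean by the true ratio as soon as it occurs. The bound $\varphi$ holds for this process as well.

In the corrected process, each $S_g^t$ is within a factor $\exp(\pm T\zeta)$ of its neighbor sum. So $\theta_a^t$ is within $\exp(\pm KT\zeta)$ of $P_a$, and $\hat c_r^t$ is within $\exp(\pm\varepsilon^2)$ of $c_r$. Lemma 9 thus applies on every tape.

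The value $\bar y_r$ depends only on means computed within distance $2T$ of $r$. If no correction occurs within distance $2T+2$ of $r$, the two processes agree on all rays that share a constraint with $r$. In that case $y_r^*$ equals the corrected $\bar y_r$, which is at most $1$. By (8), this fails with probability at most $\varepsilon/N$. Using (5),
$$\mathbb E[w\cdot y^*]\ge(1-17\varepsilon)\,\mathrm{OPT}-\frac\varepsilon N\sum_rw_r\ge(1-18\varepsilon)\,\mathrm{OPT}.$$

**Running time.** Evaluate the required quantities recursively, drawing and storing tape entries when they are first needed. Each evaluation, and each call to Sample, makes $O(s)$ recursive calls. The depth is $O(T)$, and time-zero quantities cost $\mathrm{poly}(N)$ operations and point queries. All numbers have polynomial bit length. The total time is
$$s^{O(T)}\,\mathrm{poly}(N)=N^{O_\varepsilon(\log N\log\log N)}.$$
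Rescaling $\varepsilon$ proves Theorem 2. ∎

## 6. Proof of Theorem 3

Let $f_1,\dots,f_n$ be the bidders' mass functions. The shuffled prior is
$$\bar\mu(v)=\frac1{n!}\operatorname{perm}\bigl(f_i(v_j)\bigr)_{i,j}.$$
As observed in [TW], the optimal anonymous revenue equals $\mathrm{OPT}(\bar\mu)$. An anonymous auction earns the same under the original prior as under $\bar\mu$. Conversely, running any auction after a uniformly random relabeling of the bidders gives an anonymous auction that earns its $\bar\mu$-revenue.

**Part 1.** Jerrum, Sinclair and Vigoda [JSV] give a randomized algorithm that approximates the permanent of any nonnegative matrix within a factor $1\pm\varepsilon$. With failure probability $\delta'$, it takes time polynomial in the input length, $1/\varepsilon$ and $\log(1/\delta')$.

Use it with $\delta'=\varepsilon m^{-n}$ and a separate tape section for each profile. This defines a nonnegative function $\hat\mu$, independent of the bids, that can be evaluated in polynomial time. With probability at least $1-\varepsilon$, it is within a factor $1\pm\varepsilon$ of $\bar\mu$ everywhere.

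Relabel the bidders at random and run Section 5 on $\hat\mu$. That section never uses that the total mass is $1$, and its auction is truthful for every $\hat\mu$. When $\hat\mu$ is accurate, all ray weights are correct within a factor $1\pm\varepsilon$. The expected revenue is therefore at least $(1-O(\varepsilon))\,\mathrm{OPT}(\bar\mu)$.

**Part 2.** When $B=n$, the first family of constraints in the program is redundant. It is then optimal to choose the heaviest ray for each $(i,v_{-i})$, which is the posterior-pricing rule of [TW]. Estimating the ray weights by [JSV] loses a factor $1-O(\varepsilon)$ and takes polynomial time.

**Part 3.** Let $A$ be a $d\times d$ zero-one matrix with unit diagonal. Let $P$ be its permanent, and let $P'$ be the permanent after deleting its first row and column. Then $1\le P'\le P\le d!$.

Computing $P'/P$ is #P-hard. Indeed, any zero-one matrix with nonzero permanent can be given a unit diagonal by finding a perfect matching and permuting columns. Successive ratios then determine its permanent, which is #P-hard to compute [V].

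Choose distinct positive values $c_1,\dots,c_d\le1/(4(d+1)!)$ and a parameter $\theta\in[0,1/2]$. Define $d+1$ bidders as follows.

- Bidder $j\le d$ has value $c_l$ with probability $A_{jl}/(2d)$.
- Bidder $1$ also has value $1$ with probability $1/2$.
- Bidder $d+1$ has value $c_1$ with probability $1/(2d)$, and value $2$ with probability $\theta$.

All remaining probability is on the value $0$.

Consider a bidder whose opponents bid $c_1,\dots,c_d$. Up to a common positive factor, the ray with price $2$ has weight $2\theta P$, and the ray with price $1$ has weight $\theta P+P'/2$. Every other ray has weight at most $1/4$.

An optimal anonymous auction is optimal for $\bar\mu$, so it uses only heaviest rays. If this bidder bids $1$, she therefore wins with probability $1$ when $\theta<P'/(2P)$, and with probability $0$ when $\theta>P'/(2P)$. Binary search on $\theta$, followed by rational reconstruction, recovers $P'/P$ with polynomially many allocation evaluations. ∎

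## 7. What remains open

Our benchmark is the optimal randomized auction. We do not determine the best ratio for deterministic auctions against the deterministic optimum, which [DFK] also asked about.

Theorem 1 concerns general correlated priors under the stated oracle. It does not exclude a polynomial-time approximation scheme for the special priors $\bar\mu$ that arise from anonymous auctions with limited supply.
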